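\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Psef}{Psef}
\DeclareMathOperator{\sys}{sys}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}

\begin{document}

\title[Chern numbers outside a bounded family]{Chern numbers of Calabi-Yau manifolds outside a bounded family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Calabi-Yau $n$-fold has a minimal model with an ample class $L$ such that $c_2\cdot L^{n-2}\le C\,(L^n)^{(n-2)/n}$, where $C$ depends only on $n$ and the Picard number. For each Picard number, one can take $C=8n(n+1)+1$ outside a family that is bounded up to flops. No fibration, bound on the degree or restriction on the cone of divisors is assumed. Combined with Xu's bound on the Picard number, this shows that every Calabi-Yau threefold carries, after flops, a Ricci-flat metric of unit volume whose curvature is bounded in $L^2$ by an absolute constant. A sharper form of the argument shows that Calabi-Yau threefolds of Euler number greater than $256$ are bounded up to flops. In this range, smoothing degenerate Calabi-Yau varieties therefore produces only finitely many projective families, up to flops.
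\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

The smoothing theorems of Kawamata-Namikawa \cite{KN} and Gross-Siebert \cite{GS}, unified and extended by Chan-Leung-Ma \cite{CLM} and Felten-Filip-Ruddat \cite{FFR}, turn degenerate Calabi-Yau varieties into Calabi-Yau manifolds. The supply of degenerate varieties is infinite, so one wants to know how many projective manifolds come out. This question, posed recently by Lee \cite{Lee}, is a part of Yau's problem on the finiteness of Calabi-Yau threefolds. Without projectivity there are infinitely many topological types, by work of Hashimoto-Sano \cite{HS}.

Finiteness is known in the presence of additional structure. This may be a divisor of bounded volume (Birkar \cite{Birkar}), a fibration on a threefold (Gross \cite{Gross}, Engel-Filipazzi-Greer-Mauri-Svaldi \cite{EFGMS}), a fixed underlying simply connected six-manifold (Wilson, Li; see \cite{Li}), or a non-collapsed K\"ahler metric with Ricci curvature bounded below \cite{NC}. On the numerical side, Xu \cite{Xu} has bounded the Hodge numbers of Calabi-Yau threefolds; see also \cite{UI} for the third Betti number. Bounded Hodge numbers do not by themselves give finitely many families.

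The second Chern class is a natural invariant to control next. In the Gross-Siebert picture it measures the size of the discriminant locus, and in differential geometry it is the squared $L^2$ norm of the curvature of the Ricci-flat metric. For K3 surfaces it equals $24$. In dimension $n$ the scale-invariant quantity is $c_2\cdot L^{n-2}/(L^n)^{(n-2)/n}$. The classical upper bounds for it, and those for the Euler number in \cite{KW,Kanazawa}, grow with the degree of the polarization, and the degree is exactly what one cannot bound. The purpose of this paper is to prove bounds in which the degree does not appear.

\subsection{Main results}

A \emph{Calabi-Yau $n$-fold} will be a complex projective manifold $X$ of dimension $n\geq3$ with $K_X\cong\cO_X$ whose universal cover is compact with holonomy $SU(n)$. For $n=3$ this means only that $K_X\cong \cO_X$ and $\pi_1(X)$ is finite. A set of Calabi-Yau $n$-folds is \emph{bounded up to flops} if each member has a minimal model in one fixed bounded family.

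\subsubsection{The second Chern class (\S\ref{sec:polarization}--\S\ref{sec:diagonal})}

\begin{theorem}[=Theorem \ref{thm:c2} + Theorem \ref{thm:three}]\label{thm:A}
Fix $n\ge3$ and $\rho\ge1$. There is a constant $C=C(n,\rho)$ such that every Calabi-Yau $n$-fold of Picard number $\rho$ has a minimal model $X'$ with an ample class $L$ satisfying
\[
c_2(X')\cdot L^{n-2}\ \le\ C\,(L^n)^{(n-2)/n}.
\]
Outside a set that is bounded up to flops, one can take $C=8n(n+1)+1$, and $C=33$ if $n=3$.
\end{theorem}

The class $L$ has to be chosen. On the bicubic in $\mathbb P^2\times\mathbb P^2$, the class $L=H_1+uH_2$ has $c_2\cdot L=36(1+u)$ and $L^3=9u(1+u)$, so the ratio is unbounded on the ample cone.

Xu's theorem \cite[Theorem 1.1]{Xu} states that the Picard numbers of Calabi-Yau threefolds have an absolute bound. We use it only to remove the dependence on $\rho$ in the two corollaries below. Minimal models of these threefolds are smooth, so Yau's theorem and the Chern-Weil formula give:

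\begin{corollary}
There is an absolute constant $C$ such that every Calabi-Yau threefold carries, after flops, a Ricci-flat K\"ahler metric of unit volume with $\int|\mathrm{Rm}|^2\le C$.
\end{corollary}

\subsubsection{The Euler number (\S\ref{sec:threefolds})}

\begin{theorem}[=Theorem \ref{thm:three}]\label{thm:B}
For each $\rho$, the Calabi-Yau threefolds with Picard number $\rho$ and Euler number $\chi>256$ are bounded up to flops.
\end{theorem}

The hypothesis says that $h^{1,1}>h^{2,1}+128$. It holds, for instance, for the mirror of the double octic, with $(h^{1,1},h^{2,1})=(149,1)$, and for toric hypersurfaces up to $\chi=960$.

\subsubsection{Application to smoothings}

The Euler number of a semistable smoothing of $X_0$ equals that of the smooth locus of $X_0$, because the Clemens map has tori of positive dimension as fibers over the singular locus. Also, by the Beauville-Bogomolov decomposition, a projective threefold with trivial canonical bundle and $\chi\neq0$ has finite fundamental group. Hence we obtain:

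\begin{corollary}
Consider all simple normal crossing threefolds whose smooth locus has Euler number greater than $256$, with any number of components. Their projective semistable smoothings with trivial canonical bundle form finitely many families, up to flops.
\end{corollary}

These results fall short of the full finiteness problem. We prove no finiteness for threefolds with $\chi\le256$, and for $n\geq4$ we do not remove the dependence on $\rho$.

\subsubsection{Method and related work}

The proof has three steps. First, unless $X$ has a big divisor of bounded volume, we find a polarization for which \emph{every} pseudo-effective divisor has large degree. This adapts Voronoi's construction of perfect forms to the polar transform of the volume studied by Lehmann-Xiao \cite{LX}.

Second, for such a polarization, a twist of $\Omega_X$ or $T_X$ that is pseudo-effective is almost nef outside codimension two. Otherwise a multiplier ideal would produce a divisor of small degree. The multiplicity estimate in this step is in the spirit of Ein-K\"uchle-Lazarsfeld \cite{EKL}.

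Third, we count sections on $X\times X$ by their order of vanishing along the diagonal. The diagonal is also used in \cite{Xu} to obtain uniform bounds. The resulting inequality between $c_3$ and $c_2^{3/2}$ has the shape conjectured for stable bundles by Douglas-Reinbacher-Yau \cite{DRY}.

\section*{Notation Summary}

\begin{notation}\label{not:main}
We fix a Calabi-Yau $n$-fold $X$ of Picard number $\rho$. We write $\Psef\subset N^1(X)_{\mathbb R}$ for the pseudo-effective cone and $\Lambda^+$ for the set of its \emph{non-zero integral} classes.

A \emph{minimal model} $X'$ is a projective $\mathbb Q$-factorial terminal variety isomorphic to $X$ in codimension one. Strict transform identifies the spaces $N^1$, the cones $\Psef$ and the volume functions of $X$ and $X'$. The singular locus of $X'$ has codimension at least three. So general complete intersection curves and surfaces lie in the smooth locus $U$, and $c_2(X')\cdot L^{n-2}$ is computed on such a surface. If $n=3$, then $X'$ is smooth and has the same Hodge numbers as $X$ \cite{Kollar}.

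A \emph{normalized polarization} on $X'$ is a real class $L=H/k$, where $H$ is very ample and $k=(H^n)^{1/n}$. Thus $L^n=1$. We are free to replace $H$ by a multiple. The \emph{systole} of $L$ is
\[
\sys(L):=\inf\{L^{n-1}\cdot D\mid D\in\Lambda^+\}.
\]
\end{notation}

Projective bundles parametrize rank one quotients. For a vector bundle on a smooth curve, $\mu_{\max}$ and $\mu_{\min}$ are the extreme Harder-Narasimhan slopes. They are additive under tensor products.

\section{Polarizations of large systole}\label{sec:polarization}

\subsection{Divisors of bounded volume}

We use two results of Birkar \cite[Corollaries 1.4 \& 1.6]{Birkar} on projective klt varieties of dimension $n$ with trivial canonical class. First, there is an $m=m(n)$ such that $|mB|$ is birational for every big integral divisor $B$. Second, those varieties that carry a nef and big integral divisor of volume at most a fixed number form a bounded family.

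\begin{lemma}\label{lem:bounded}
For each $v$, the Calabi-Yau $n$-folds with a big integral divisor $B$ of volume at most $v$ are bounded up to flops.
\end{lemma}

\begin{proof}
The moving part $M$ of $|mB|$ is big and has volume at most $m^nv$. By \cite{BCHM}, an $M$-minimal model program makes it nef. No divisor is contracted, since $M$ is movable. Now apply Birkar's second result.
\end{proof}

\subsection{Perfect functionals}

\begin{prop}\label{prop:dichotomy}
Let $R>0$. Either $X$ has a big integral divisor of volume at most $(2\rho R)^n$, or some minimal model of $X$ has a normalized polarization with $\sys(L)\ge R$.
\end{prop}

\begin{proof}
Assume that the first alternative fails. Let $\mathcal K$ be the closed convex set of linear functionals on $N^1(X)_{\mathbb R}$ that are at least $1$ on $\Lambda^+$. These functionals are non-negative on $\Psef$. Call $\ell$ \emph{positive} if $\ell>0$ on $\Psef\setminus\{0\}$, and put
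\[
\mathfrak M(\ell):=\inf_{B\text{ big}}\ \ell(B)/\vol(B)^{1/n}.
\]

\emph{Step 1: there is a positive $\ell\in\mathcal K$ with $\mathfrak M(\ell)<1/(2R)$.}
The degree with respect to an ample divisor is a positive element of $\mathcal K$. Among all positive $\ell\in\mathcal K$, choose one for which
\[
V:=\operatorname{span}\{D\in\Lambda^+\mid \ell(D)=1\}
\]
has maximal dimension. Choose a basis $D_1,\dots,D_r$ of $V$ from this spanning set. If $V$ contains a big class, then $B=\sum D_i$ is big, because every $D_i$ is pseudo-effective. In that case $\mathfrak M(\ell)\le\rho/\vol(B)^{1/n}<1/(2R)$.

Otherwise there is a functional $\eta\ne0$ that vanishes on $V$ and is non-negative on $\Psef$. Put $\ell_u=\ell-u\eta$, and let $u_*\geq 0$ be the largest $u$ with $\ell_u\in\mathcal K$. Suppose that $\ell_{u_*}$ were positive. Then only finitely many $D\in\Lambda^+$ would satisfy $\ell_u(D)\le2$ for some $u$ near $u_*$. One of them would have $\ell_{u_*}(D)=1$ and $\eta(D)>0$, contradicting the maximality of $V$. Hence $u_*>0$, and $\ell_{u_*}(N)=0$ for some non-zero $N\in\Psef$.

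Since $\ell_{u_*}\ge1$ on prime divisors, the negative part of the divisorial Zariski decomposition \cite{Nakayama} of $N$ vanishes. So $N$ lies in the closed movable cone. For $A$ ample and $w\ge0$ we then have
\[
\vol(A+wN)\ge nw\,A^{n-1}\cdot N .
\]
Indeed, for a linear system without fixed components this follows by resolving the base locus, and the general case follows by continuity. The right side tends to infinity with $w$, while $\ell_{u_*}(A+wN)$ is constant. Thus $\mathfrak M(\ell_{u_*})=0$. The function $\mathfrak M$ is upper semicontinuous, so $\ell_u$ has the required properties for $u$ slightly less than $u_*$.

\emph{Step 2: construction of $L$.}
Take $\ell$ as in Step 1. The slice $\Psef\cap\{\ell=1\}$ is compact, so $\vol$ attains its maximum on it at a big class $L_0$. The volume is $C^1$ on the big cone \cite{BFJ}, and by homogeneity the differential of $\vol^{1/n}$ at $L_0$ is $\ell/\mathfrak M(\ell)$. Since $\ell$ is positive, on a neighborhood $\mathcal N$ of $L_0$ we have
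\begin{equation}\label{eqn:gradient}
d(\vol^{1/n})(D)\ge R\,\ell(D)\ge R\qquad\text{for all }D\in\Lambda^+.
\end{equation}
Pick a rational $L_1\in\mathcal N$ and run an $L_1$-minimal model program $X\dashrightarrow X'$ \cite{BCHM}. If it contracted a prime divisor $D$, then $\vol(L_1+uD)$ would be constant for $u\ge0$, against \eqref{eqn:gradient}. So $X'$ is a minimal model on which $L_1$ is nef, and $\mathcal N$ contains a rational class that is ample on $X'$. Let $L$ be its normalization. At this class $d(\vol^{1/n})(D)=L^{n-1}\cdot D$, so $\sys(L)\geq R$.
\end{proof}

\begin{example}\label{ex:K3-I}
K3 surfaces serve as a running example, although they are outside our range of dimensions. A K3 surface of Picard number one and degree $2d$ has $\sys(L)=\sqrt{2d}$. So in dimension two, polarizations of arbitrarily large systole do occur.
\end{example}

\section{Positivity of the tangent and cotangent bundles}\label{sec:positivity}

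Fix a minimal model $X'$ with a normalized polarization $L=H/k$. Let $E$ be either the cotangent or the tangent bundle, on $X$ or on $U$ according to context.

\subsection{Subsheaves of symmetric powers}

Campana-P\u{a}un \cite[Theorem 1.2]{CP} proved that, on a projective manifold with pseudo-effective canonical class, every torsion-free quotient of a tensor power of the cotangent bundle has pseudo-effective determinant. This applies to quotients of $\Sym^qE$, because $T_X\cong\Omega_X^{n-1}$.

\begin{lemma}\label{lem:subsheaf}
Let $F\subset\Sym^qE$ be a non-zero coherent subsheaf on $U$ whose cokernel has support of codimension at most one. Then $-c_1(F)\in\Lambda^+$.
\end{lemma}

\begin{proof}
The statement concerns only codimension one, so we may work on $X$. Let $Q$ be the cokernel and $Q_0$ its torsion subsheaf. Then $-c_1(F)=c_1(Q_0)+c_1(Q/Q_0)$. The first term is effective and the second is pseudo-effective. If $Q=Q_0$, the first term is non-zero by hypothesis. If $Q\neq Q_0$, the second has positive degree because $\Sym^qE$ is stable. Stability holds since the Ricci-flat metric makes this bundle Hermite-Einstein with irreducible holonomy.
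\end{proof}

In particular $E$ is $H$-semistable. By Flenner's restriction theorem \cite{Flenner}, after replacing $H$ by a multiple, $E|_C$ is semistable for a general curve $C$ cut out by $n-1$ members of $|H|$. We assume this from now on.

\begin{definition}\label{def:threshold}
Let $\pi:P=\mathbb P(E)\to U$, with tautological class $\xi$. The \emph{effective threshold} of $E$ is
\[
t_0(E):=\inf\{ak/m\mid m>0,\ H^0(U,\Sym^mE(aH))\ne0\}\ \geq 0.
\]
\end{definition}

A section as in the definition has a zero divisor $m\Theta$ on $P$, where $\Theta$ is an effective $\mathbb Q$-divisor of class $\xi+tL$ and $t=ak/m$.

\subsection{The locus of high multiplicity}

We use the semipositivity theorem of Berndtsson, P\u{a}un and Takayama in the following form \cite[Theorem 21.1]{HPS}. Let $f:Y\to C$ be a surjective morphism from a projective manifold to a smooth curve. If $\Delta$ is an effective $\mathbb Q$-divisor and $M$ is a line bundle with $M-\Delta$ ample, then $f_*(\omega_{Y/C}\otimes M\otimes\cJ(\Delta))$ has non-negative degree.

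\begin{lemma}\label{lem:multiplicity}
Given $T,\theta>0$, there is $R=R(n,T,\theta)$ with the following property. If $\sys(L)\ge R$ and $\Theta$ is as above with $t\le T$, then the closed set
\[
B:=\pi\{z\in P\mid\mult_z\Theta\ge\theta\}
\]
has codimension at least two in $U$.
\end{lemma}

\begin{proof}
Put $q=\lceil(2n-1)/\theta\rceil$ and $\cJ=\cJ(P,q\Theta)$, and let
\[
F:=\pi_*(\cJ(q\Theta)\otimes\cO(q\xi))\subset\Sym^qE .
\]
We have $K_{P/U}=-n\xi$, so relative Nadel vanishing gives $R^i\pi_*(\cJ\otimes\cO(j\xi))=0$ for $i>0$ and $j>q-n$. By Castelnuovo-Mumford regularity, $\cJ\otimes\cO(q\xi)$ is relatively globally generated. Hence $F\neq0$.

If $\mult_z\Theta\ge\theta$, then $\mult_z(q\Theta)\ge\dim P$, so $\cJ$ vanishes at $z$ \cite[Proposition 9.3.2]{Laz}. All local sections of $F$ then vanish at $z$. Thus $B$ lies in the support of $\Sym^qE/F$. If $B$ had codimension at most one, Lemma \ref{lem:subsheaf} would give
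\begin{equation}\label{eqn:lower}
-c_1(F)\cdot L^{n-1}\ge R.
\end{equation}

Now take a general complete intersection curve $C$ and put $P_C=\pi^{-1}(C)$. We apply the generic restriction theorem for multiplier ideals \cite[Example 9.5.9]{Laz} and the vanishing above, one hyperplane at a time. This gives
\[
F|_C=\pi_*\big(\cJ(P_C,q\Theta|_{P_C})\otimes\cO(q\xi)\big).
\]
Choose a line bundle $A$ on $C$ with $qt\,L\cdot C<\deg A\le qt\,L\cdot C+1$, and let $M=(q+n)\xi+\pi^*A$. Then $M-q\Theta|_{P_C}$ is numerically $n\xi$ plus a positive multiple of a fiber. It is ample because $E|_C$ is semistable of degree zero. Semipositivity gives $\deg(F|_C\otimes A)\ge0$. Dividing by $L\cdot C=k^{n-1}\ge1$, we obtain
\[
-c_1(F)\cdot L^{n-1}\le (qt+1)\rk F\le(qT+1)\binom{q+n-1}{n-1}.
\]
Any $R$ larger than the right side contradicts \eqref{eqn:lower}.
\end{proof}

\subsection{From effectivity to nefness}

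\begin{prop}[Key Proposition]\label{prop:key}
Given $T,\varepsilon>0$, there is $R=R(n,T,\varepsilon)$ with the following property. If $\sys(L)\ge R$ and $t_0=t_0(E)\le T$, then there is a closed set $B\subset U$ of codimension at least two such that
\[
(\xi+(t_0+\varepsilon)L)\cdot\Gamma\ge0
\]
for every complete irreducible curve $\Gamma\subset P$ with $\pi(\Gamma)\not\subset B$. In particular, $\xi+(t_0+\varepsilon)L$ is nef on $P_S=\pi^{-1}(S)$ for a general complete intersection surface $S$.
\end{prop}

\begin{proof}
Choose $\Theta$ with $t\le t_0+\varepsilon/2$. Put $\theta=\varepsilon/(2n(T+\varepsilon))$, and take $R$ and $B$ from Lemma \ref{lem:multiplicity}, applied with $T+\varepsilon$ in place of $T$. Let $t_1$ be the least non-negative number such that $\xi+t_1L$ is non-negative on all curves $\Gamma$ as in the statement. It is finite because some twist of $E$ is globally generated on $U$.

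Suppose that $t_1>t_0+\varepsilon$. Then $(t_1-t)/(nt_1)>\theta$. By the minimality of $t_1$, there is a curve $\Gamma$ with $\pi(\Gamma)\not\subset B$ and
\[
d:=L\cdot\Gamma>0,\qquad \xi\cdot\Gamma=-t'd,\qquad \frac{t'-t}{nt_1}>\theta .
\]
We pull all bundles back to the normalization of $\Gamma$. The class $\xi+t_1L$ is nef over the curve $\pi(\Gamma)$, so $\mu_{\min}(E)\ge-t_1d$. As $\deg E=0$, it follows that
\[
\mu_{\max}(E)\le(n-1)t_1d,\qquad \mu_{\max}(E^\vee)\le t_1d .
\]
The bundle $\Omega_P$ is an extension of $\Omega_{P/U}\subset E\otimes\cO(-\xi)$ by $\Omega_U$, and $\Omega_U$ is $E$ or $E^\vee$. Since $t'\le t_1$, we get $\mu_{\max}(\Omega_P)\le nt_1d$.

Let $j\geq 0$ be the multiplicity of $m\Theta$ at a general point of $\Gamma$. The section defining $m\Theta$ vanishes to order at least $j$ at every point of $\Gamma$. Its $j$-th order Taylor coefficient is therefore a non-zero section of $\Sym^j\Omega_P\otimes\cO(m\Theta)$ along $\Gamma$. Hence
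\[
0\le j\,nt_1d+m(t-t')d,
\]
which gives $j/m>\theta$. So $\pi(\Gamma)\subset B$, a contradiction.

For the last statement, a general $S$ meets $B$ in finitely many points, and $\xi$ is positive on curves in the fibers of $\pi$.
\end{proof}

\section{Sections along the diagonal}\label{sec:diagonal}

Filter $H^0(X',mH)\otimes H^0(X',mH)$ by the order of vanishing along the diagonal of $U\times U$. The $j$-th graded piece embeds in $H^0(U,\Sym^j\Omega_U(2mH))$, which is zero unless $jt_0(\Omega)\le2mk$. Thus
\begin{equation}\label{eqn:diagonal}
h^0(X',mH)^2\le\sum_{j\,t_0(\Omega)\,\le\, 2mk}h^0(U,\Sym^j\Omega_U(2mH)).
\end{equation}

\begin{lemma}\label{lem:four}
For every normalized polarization, $t_0(\Omega)\le4$.
\end{lemma}

\begin{proof}
Let $r_j=\binom{j+n-1}{n-1}$ be the rank of $\Sym^j\Omega_U$. On a curve, a semistable bundle of rank $r$ and slope $\mu$ has no sections if $\mu<0$, and at most $r(\mu+1)$ otherwise. The conormal bundle of $C$ is $\cO_C(-H)^{\oplus(n-1)}$. Filtering by the order of vanishing along $C$, we obtain
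\begin{equation}\label{eqn:crude}
\begin{split}
h^0(U,\Sym^j\Omega_U(aH))&\le r_j\sum_{i=0}^a\binom{i+n-2}{n-2}\big((a-i)k^n+1\big)\\
&=r_j\Big(\frac{(ak)^n}{n!}+O(a^{n-1})\Big),
\end{split}
\end{equation}
where the implied constant is independent of $j$. We may assume that $t_0=t_0(\Omega)>0$. Then \eqref{eqn:diagonal} gives
\[
\Big(\frac{(mk)^n}{n!}\Big)^2\le(1+o(1))\,\frac{(2mk/t_0)^n}{n!}\cdot\frac{(2mk)^n}{n!}
\]
as $m\to\infty$. Hence $t_0\le 4$.
\end{proof}

\begin{theorem}\label{thm:c2}
Outside a set that is bounded up to flops, every Calabi-Yau $n$-fold of Picard number $\rho$ has a minimal model with a normalized polarization such that $c_2\cdot L^{n-2}\le8n(n+1)+1$. With a constant $C(n,\rho)$ on the right side, this holds without exception.
\end{theorem}

\begin{proof}
Since $c_1(E)=0$, on a general complete intersection surface we have
\begin{equation}\label{eqn:segre}
k^{2-n}\,(\xi+tL)^{n+1}\cdot P_S=\binom{n+1}{2}t^2-c_2(X')\cdot L^{n-2}.
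\end{equation}
Choose $\varepsilon>0$ with $\binom{n+1}2(4+\varepsilon)^2\le8n(n+1)+1$, and let $R=R(n,4,\varepsilon)$ be as in Proposition \ref{prop:key}. By Proposition \ref{prop:dichotomy} and Lemma \ref{lem:bounded}, outside a set that is bounded up to flops there is a pair $(X',L)$ with $\sys(L)\ge R$. By Lemma \ref{lem:four} and Proposition \ref{prop:key}, the expression \eqref{eqn:segre} for $E=\Omega$ is non-negative at $t=4+\varepsilon$. This proves the first statement.

Each remaining manifold has a minimal model with a very ample $H$ for which $k$ is bounded in terms of $n$ and $\rho$. The bundle $\Omega_U(2H)$ is globally generated, so \eqref{eqn:segre} is non-negative at $t=2k$. This proves the second statement.
\end{proof}

\section{Threefolds}\label{sec:threefolds}

The estimate \eqref{eqn:crude} ignores $c_2$. For $n=3$ we now use Proposition \ref{prop:key} to improve it. Here $U=X'$ is smooth and $P$ is a projective fivefold. The number $c_2(X')\cdot L$ is non-negative by Yau's theorem, and we write
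\[
c_2(X')\cdot L=6\tau^2,\qquad\tau\ge0 .
\]
We put $v_E(t):=\vol(\xi+tL)$ and
\[
\varphi(t):=\begin{cases}10t^3-30\tau^2t+20\tau^3=10(t-\tau)^2(t+2\tau)& \text{for } t\ge\tau,\\ 0&\text{for } t\le\tau.\end{cases}
\]
On $P$ we have $\xi^2L^3=1$, $\xi^3L^2=0$, $\xi^4L=-6\tau^2$ and $\xi^5=c_3(E)$. So for $t\ge\tau$,
\begin{equation}\label{eqn:cubic}
(\xi+tL)^5=\varphi(t)+c_3(E)-20\tau^3 .
\end{equation}

In \S\ref{sec:volume} and \S\ref{sec:bounds} we fix $0<\varepsilon\le1$ and assume that $\sys(L)\ge R(3,10,\varepsilon)$, the constant of Proposition \ref{prop:key}. Constants implied in $O(\varepsilon)$ are absolute.

\subsection{The volume function}\label{sec:volume}

\begin{lemma}\label{lem:tangent}
We have $t_0(T_{X'})\le10$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:four} and Proposition \ref{prop:key}, the twist of $\Omega_{X'}$ by $5L$ is nef on every curve not contained in $B$. The same then holds for the twist of $T_{X'}=\wedge^2\Omega_{X'}$ by $10L$. So on $\mathbb P(T_{X'})$ the class $\xi+10L$ is non-negative on the general member of every covering family of curves. By \cite{BDPP} it is pseudo-effective. Since $\xi+tL$ is ample for $t\gg0$, it is big for every $t>10$.
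\end{proof}

Proposition \ref{prop:key} therefore applies to both choices of $E$.

\begin{lemma}\label{lem:volume}
Put $t_*=t_0(E)+\varepsilon$. Then:
\begin{enumerate}
\item $t_*\ge\tau$ and $v_E(t_*)=O(\varepsilon)$;
\item $v_E(t)\le\varphi(t)+O(\varepsilon)$ for all $t$;
\item $v_E(t)\ge(\xi+tL)^5$ for $t\ge t_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a general $S\in|H|$ and put $w(t)=k^{-1}\vol((\xi+tL)|_{P_S})$. This function is non-decreasing. For $t\ge t_*$ the class is nef on $P_S$, so $w(t)=6t^2-6\tau^2$. In particular $t_*\ge\tau$.

The derivative of the volume in the direction of a prime divisor is the dimension times the restricted volume \cite[Corollary C]{BFJ}. The restricted volume is at most the volume of the restriction. Hence $v_E'\le5w$ on $(t_0,\infty)$, while $v_E=0$ on $(-\infty,t_0]$. As $t_*\le11$, we get $v_E(t_*)\le30\cdot11^2\,\varepsilon$. This proves (1). For $t\ge t_*$ we have $5w=\varphi'$, which gives (2).

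For (3), by continuity we may assume that $t=ak/j>t_*$ with $a,j$ positive integers. Then $j\xi+aH$ is ample on $P_S$, and $H$ is nef there. By Fujita's vanishing theorem \cite[Theorem 1.4.35]{Laz}, for $l\gg0$,
\[
H^1(S,\Sym^{lj}E(bH))=0\qquad\text{for all }b\ge la .
\]
So $H^2(X',\Sym^{lj}E(bH))$ injects into $H^2(X',\Sym^{lj}E((b+1)H))$ for all $b\geq la$. By Serre vanishing these groups are zero. Therefore $h^0\ge h^0-h^1+h^2-h^3$ for the bundle $\Sym^{lj}E(laH)$, and Riemann-Roch on $P$ gives (3).
\end{proof}

\subsection{Bounds on the Chern numbers}\label{sec:bounds}

\begin{prop}\label{prop:chern}
We have $\chi(X')\le20\tau^3+O(\varepsilon)$. For $\varepsilon$ small, we also have $\tau^3\le 64/5+O(\varepsilon)$.
\end{prop}

\begin{proof}
Take $E=T_{X'}$, so that $c_3(E)=\chi(X')$. By \eqref{eqn:cubic} and Lemma \ref{lem:volume},
\[
\chi(X')-20\tau^3\le(\xi+t_*L)^5\le v_E(t_*)=O(\varepsilon).
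\]

For the second bound take $E=\Omega_{X'}$. We may assume that $\tau\ge2$, so that $t_0\ge\tau-\varepsilon\geq 1$. For $s\geq0$ put
\[
f_m(s):=(mk)^{-5}\,h^0\big(X',\Sym^{\lfloor mks\rfloor}\Omega_{X'}(2mH)\big).
\]
These functions are supported in $[0,3]$ and are uniformly bounded by \eqref{eqn:crude}. Moreover $\limsup_m f_m(s)\le\vol(s\xi+2L)/5!$, as one sees by adding a small ample class and using the continuity of the volume. The left side of \eqref{eqn:diagonal} is asymptotic to $(mk)^6/36$. So Fatou's lemma and Lemma \ref{lem:volume}(2) give
\[
\frac{5!}{36}\le\int_0^{2}s^5\,v_E(2/s)\,ds\le\int_0^{2/\tau}s^5\varphi(2/s)\,ds+O(\varepsilon).
\]
With $s=2y/\tau$, the last integral is
\[
\frac{640}{\tau^3}\int_0^1y^2(1-3y^2+2y^3)\,dy=\frac{128}{3\tau^3}.
\]
Thus $10/3\le128/(3\tau^3)+O(\varepsilon)$, as required.
\end{proof}

\begin{example}
Continuing Example \ref{ex:K3-I}, the same computation for a K3 surface of large degree gives $v_\Omega(t)\le\max(3t^2-c_2,0)+O(\varepsilon)$. As $\varepsilon\to0$, the count along the diagonal becomes
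\[
\frac{3!}{4}\le\int_0^{\sqrt{12/c_2}}(12s-c_2s^3)\,ds=\frac{36}{c_2},
\]
that is, $c_2\le24$. So the method is sharp in dimension two.
\end{example}

\subsection{Boundedness}

\begin{theorem}\label{thm:three}
There is an absolute constant $R$ such that every Calabi-Yau threefold $X$ of Picard number $\rho$ satisfies one of the following:
\begin{enumerate}
\item $X$ has a big integral divisor of volume at most $(2\rho R)^3$;
\item $\chi(X)\le256$, and some minimal model of $X$ has a normalized polarization with $c_2\cdot L<33$.
\end{enumerate}
For each $\rho$, the threefolds in (1) are bounded up to flops.
\end{theorem}

\begin{proof}
We have $20\cdot\frac{64}5=256$ and $6\,(64/5)^{2/3}<32.9$. Fix $\varepsilon$ so small that Proposition \ref{prop:chern} gives $\chi(X')<257$ and $6\tau^2<33$, and put $R=R(3,10,\varepsilon)$. If (1) fails, Proposition \ref{prop:dichotomy} provides $(X',L)$ with $\sys(L)\ge R$. Then (2) holds, because $\chi(X)=\chi(X')$. The last statement is Lemma \ref{lem:bounded}.
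\end{proof}

\end{document}
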